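# The homology cobordism group is not generated by surgeries on knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Dehn surgeries on knots in $S^3$ do not generate the smooth homology cobordism group $\Theta$. More generally, for every $k$, the quotient of $\Theta$ by the subgroup generated by integral surgeries on $k$-component links contains $\mathbb Z^\infty$. The obstruction comes from a Klein four-group symmetry of mod 2 instanton homology. The examples are surgeries on links with prescribed triple linking numbers.

## 1. Introduction

Which 3-manifolds are needed to generate $\Theta$? Cochran and Tanner [CT] used cup products to find homology cobordism classes with no Seifert fibered representative, and asked about the case of homology spheres. Stoffregen [St] found such classes in $\Theta$. Hendricks, Hom, Stoffregen and Zemke [HHSZ] proved that the quotient of $\Theta$ by Seifert spaces is infinitely generated. Mares, Nozaki and Taniguchi [MNT] recently proved that graph manifolds do not generate $\Theta$. Their example is itself a surgery on a knot.

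Whether surgeries on knots generate $\Theta$ is asked in [HHSZ] and in Hom's ICM survey [Ho], where a negative answer is described as seemingly "beyond the capabilities of current tools". The best previous results concern representatives of a class.

- Nozaki, Sato and Taniguchi [NST] found classes containing no surgery on a knot, such as $2[\Sigma(2,3,5)]-[\Sigma(2,3,11)]$.
- Daemi, Liu and Miller Eismeier [DLM] proved that Frøyshov's invariant $q_3$ [Fr] bounds the surgery number. Consequently every representative of $n[\Sigma(2,3,5)]$ needs at least $n$ surgery curves.

These classes are integer combinations of knot surgeries, so they leave the question open. We answer it.

Let $\Theta_k\subset\Theta$ be the subgroup generated by the homology spheres obtained by integral surgery on links in $S^3$ with at most $k$ components. A $1/n$-surgery on a knot is an integral surgery on the knot together with a meridian. So every homology sphere obtained by Dehn surgery on a knot lies in $\Theta_2$. Likewise, those obtained by Dehn surgery on algebraically split $k$-component links lie in $\Theta_{2k}$.

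**Theorem A.** *For every $k$, the group $\Theta/\Theta_k$ contains $\mathbb Z^\infty$. In particular, $\Theta$ is not generated by Dehn surgeries on knots in $S^3$, even after tensoring with $\mathbb Q$.*

Here are the examples. Start with a split union of $N$ Borromean rings $(U_i,V_i,W_{ii})$. For each pair $i\ne j$ in turn, add a knot $W_{ij}$ that represents the commutator of meridians of $U_i$ and $V_j$ in the complement of the link built so far. The result is an algebraically split link $L_N$. For suitable orientations, its only nonzero triple linking numbers, up to permutation, are
$$\bar\mu(U_i,V_j,W_{ij})=1\qquad(1\le i,j\le N).$$
Let $Y_{N,m}$ be the homology sphere given by $-1/m$-surgery on every component of $L_N$.

**Theorem B.** *If $k\geq1$, $N>24k$, and $m$ is sufficiently large in terms of $N$, then $Y_{N,m}$ has infinite order in $\Theta/\Theta_k$.*

Theorem A follows. Since $\Theta=\bigcup_k\Theta_k$, we can choose $k=k_1<k_2<\cdots$ and elements of $\Theta_{k_{i+1}}$ of infinite order modulo $\Theta_{k_i}$. These elements are linearly independent modulo $\Theta_k$.

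**Method and sources.** Section 2 constructs an equivariant instanton complex weighted by energy. Section 3 shows that a $k$-component surgery description bounds the torsion of this complex, and that the bound does not grow under tensor products. Section 4 shows that the relevant small Chern–Simons values of $Y_{N,m}$ are governed by the triple linking numbers, that is, by the cup product form of the zero-surgery studied in [CT]. These values lie in a narrow band independent of $N$. Section 5 shows that the band is incompatible with the torsion bound.

The use of Chern–Simons levels follows [Fu, FS, Da, NST]. The role of $w_3$ for indefinite cobordisms comes from [Fr, DLM], and the construction by families follows [SS]. The algebra is inspired by torsion order bounds in knot Floer homology [AE, DHST], boundary depth [Us], and secondary Upsilon invariants [KiL].

We use the standard compactness, transversality and gluing theorems for perturbed instantons, including finite-dimensional families of perturbations [Do, KM]. All counts are mod 2. Energies are always too small for bubbling.

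## 2. Equivariant instanton complexes

### 2.1. Conventions

Put $T^3=S^1\times T^2$ and $Y^\sharp=Y\#T^3$. Our 4-manifolds are built from $F\times T^2$, with $F$ a surface, by sums with other 4-manifolds at points or along arcs. All these spaces map to $T^2$. Unless stated otherwise, we use the pullback of the degree one $U(2)$-bundle on $T^2$ and the determinant-one gauge group. There are then no reducible solutions. "Flat" means projectively flat. The group
$$G=H^1(T^2;\mathbb F_2)=\langle\iota_1,\iota_2\rangle$$
acts on all configuration spaces by tensoring with flat real line bundles.

A flat connection on $Y^\sharp$ can be normalized to have the quaternions $\mathbf i,\mathbf j$ as holonomies on $T^2$. Its holonomy around $S^1$ is $\pm1$, which we call its *sign*. Thus the flat set is $\operatorname{Hom}(\pi_1Y,SU(2))\times\{\pm\}$, and $G$ acts by conjugation by $\mathbf i,\mathbf j,\mathbf k$. Write $\theta=(1,+)$.

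Only finitely many manifolds occur in any argument. Once they are fixed, perturbations are taken as small as needed, so each perturbed critical point is close to a flat connection. Define the *energy* $e$ of a solution to be its topological energy after joining its limits by short paths to nearby flat connections. The basic instanton on $S^4$ has $e=1$.

Energy is additive and takes values in a discrete set independent of the perturbation. By Uhlenbeck compactness, for small perturbations every solution has $e\ge0$, and solutions with $e=0$ are close to flat connections. The connections $(1,\pm)$ have the same adjoint connection, so paths between them have $e\in\frac14\mathbb Z$.

Use a fixed metric on the punctured $T^3$ in every $Y^\sharp$. Fix $\kappa\in(0,1/4)$, independent of $Y$, so small that a trajectory with $e<\kappa$ stays close to one of the two flat connections on this punctured torus. Such trajectories preserve the sign. Our coefficient ring is
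$$\Lambda=\mathbb F_2[T^e:e\in\mathbb R_{\ge0}]/(T^\kappa),$$
and solutions are counted with weight $T^e$. We may reduce further modulo any smaller power of $T$.

For a critical point $g$, put $\delta(g)=\operatorname{ind}(z)-8e(z)$, where $z$ is any path from $g$ to $\theta$. On a cobordism $W$, the index formula reads
$$\operatorname{ind}=8e+\sum\delta(g_{\rm in})-\sum\delta(g_{\rm out})+d(W)\tag{1}$$
for a constant $d(W)$. We use the real grading
$$\deg g=\delta(g),\qquad\deg T^e=-8e.$$

### 2.2. The complexes

Let $Y$ be a homology sphere. The points $(1,\pm)$ are nondegenerate. Since $\pi_1Y$ is perfect, $G$ acts freely on all other flat connections.

Use $G$-invariant holonomy perturbations, obtained by summing cylinder functions over $G$. Cylinder functions separate points and tangent vectors, so invariance imposes no constraint near a connection with trivial $G$-stabilizer. The usual transversality argument therefore makes all critical points nondegenerate, and makes every trajectory with a limit in a free orbit regular. Any other trajectory with $e<\kappa$ has $e=0$ and is constant.

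We obtain a finitely generated free $\Lambda$-complex $(\widetilde C(Y),\partial)$, with $\partial$ of degree $-1$. The group $G$ acts by chain maps that permute the generators. The complex splits according to sign, and $C(Y)$ denotes the summand of sign $+$. Since $\theta$ is isolated in the flat set, nonconstant trajectories starting or ending at $\theta$ have $e>0$. On $\widetilde C(S^3)$ the differential vanishes and the action is trivial.

We also need $Q=S^1\times S^2$. The flat set of $Q^\sharp$ consists of two Morse–Bott copies of $SU(2)$. Perturb by a small multiple of the trace of the holonomy around the circle in $Q$. Each copy then has two critical points, both fixed by $G$. Nonconstant trajectories with $e<\kappa$ have $e=0$ and index $3$, so they cannot break off from regular moduli spaces of dimension at most one. Thus $\widetilde C(Q)$ also has zero differential and trivial action.

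For disjoint unions we take tensor products with the diagonal action. The *Borel complex* of a $G$-complex $C$ is
$$B(C)=C[x,y],\qquad D=\partial+x(1+\iota_1)+y(1+\iota_2),\qquad \deg x=\deg y=-1.$$
It is the usual complex for group cohomology. Its cup product is the $\Lambda$-bilinear chain map
$$B(C)\otimes B(C')\to B(C\otimes C'),\qquad cx^iy^j\cup c'x^{i'}y^{j'}=(c\otimes\iota_1^i\iota_2^jc')\,x^{i+i'}y^{j+j'}.\tag{2}$$

### 2.3. Cobordism maps

Let $W$ have ends of the above types, with incoming complex $C$ and outgoing complex $C'$. Give $EG=S^\infty\times S^\infty$ its standard cell structure, with one orbit of cells in each bidimension $(i,j)$.

Choose, cell by cell, a generic equivariant map from $EG$ to a small convex set of perturbations supported in a compact part of $W$. These additional perturbations need not be invariant. Since $G$ permutes the cells freely, this requires only ordinary transversality.

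Let $\phi_{ij}:C\to C'$ count the isolated solutions over the $(i,j)$-cell. The ends of one-dimensional moduli spaces give
$$\partial\phi_{ij}+\phi_{ij}\partial=\phi_{i-1,j}+\iota_1\phi_{i-1,j}\iota_1+\phi_{i,j-1}+\iota_2\phi_{i,j-1}\iota_2 .$$
By (1), only finitely many cells carry solutions. So we have a cocycle, and a class
$$[W]\in H^*(G;\operatorname{Hom}(C,C')).$$
Equivalently, we have a $\Lambda[x,y]$-linear chain map of degree $d(W)$,
$$\Phi_W=\sum x^iy^j\phi_{ij}\iota_1^i\iota_2^j:B(C)\to B(C').\tag{3}$$
Under (3), coboundaries become null-homotopic maps and cup products become compositions.

The class $[W]$ is independent of the interior metric and the family, by the same count over $[0,1]\times EG$. A product cobordism of a homology sphere gives the identity, as the constant family shows.

Gluing along a connected separating 3-manifold gives the cup product of the classes. Indeed, stretch the neck and use the product family over $EG\times EG$. By the gluing theorem, the count over a product cell is the composite of the two counts. The space $EG\times EG$ is another model for $EG$, and comparing the two models by a cellular diagonal gives the cup product.

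### 2.4. Local maps

Consider tensor products of complexes $C(Y_j)$ of homology spheres, and write $\theta$ also for $\theta\otimes\cdots\otimes\theta$. A $\Lambda[x,y]$-linear chain map between their Borel complexes is *local* if it has degree $0$ and its $(\theta,\theta)$ entry has constant term $1$. A cycle is *local* if it has degree $0$ and its $\theta$-coefficient has constant term $1$.

**Lemma 2.1.**

1. *Composites of local maps are local. Local maps and cup products preserve local cycles.*
2. *A cobordism $W:Y\to Y'$ of homology spheres with $H_1(W;\mathbb Z)=0$ and $b^+(W)=0$ gives a local map $B(C(Y))\to B(C(Y'))$.*
3. *There are local maps in both directions between $B(\bigotimes_j C(Y_j))$ and $B(C(\#_jY_j))$.*

*Proof.* (1) Set all positive powers of $T$ equal to zero. Each $G$-complex becomes the direct sum of $\mathbb F_2\theta$ and a bounded complex of free $\mathbb F_2[G]$-modules. Over $\mathbb F_2(x,y)$, the Borel complex of the second summand is acyclic. So the homology is spanned by $\theta$, and a map acts on it by its $(\theta,\theta)$ entry, which is a constant for degree reasons. Hence these entries multiply. The same applies to cycles. The claim about cup products follows from (2).

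(2) Sum $W$ with $I\times T^3$ along an arc, and take the component of (3) between the summands of sign $+$. The cohomology of $T^2$ with coefficients in its flat adjoint bundle vanishes. By Mayer–Vietoris, the flat connection that is trivial on $W$ has deformation space $H^1(W)\otimes\mathfrak{su}(2)=0$ and obstruction space $H^+(W)\otimes\mathfrak{su}(2)=0$. So $d=0$, and this connection contributes $1$ to the $(\theta,\theta)$ entry.

The other flat connections with limits $\theta$ form a compact set. On it $G$ acts freely, because $\pi_1W$ is perfect. Their contribution is the mod 2 degree of the instanton equation on an invariant neighborhood of this set. We may compute it with the additional perturbation turned off. The equation then descends to the quotient by $G$, so the degree is a multiple of $|G|$ and vanishes.

(3) Let $F$ be a disk with one hole for each $Y_j$. Join the holes to the outer boundary by disjoint arcs, and sum $I\times Y_j$ into $F\times T^2$ along the $j$th arc. This gives a cobordism from $\bigsqcup Y_j^\sharp$ to $(\#Y_j)^\sharp$. It has exactly one flat connection with all limits $\theta$, and this connection is regular of index zero, as in (2). The same holds for the reversed cobordism. ∎

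## 3. An obstruction to membership in $\Theta_k$

In this section we work modulo $T^a$, where $0<a\le\kappa$. Let $K=\mathbb F_2(s_1,s_2)$ and $\mathcal O=K\otimes\Lambda$. Every nonzero element of $\mathcal O$ is a unit times a power of $T$. For $\tau>0$, let $B_\tau(C)$ be the differential $\mathcal O$-module obtained from $B(C)$ by substituting
$$x=s_1T^\tau,\qquad y=s_2T^\tau .$$
Fix $k$ and put $\beta=3k\tau$.

For a nonzero polynomial $f$ over $\mathbb F_2$, the operator $f(s_1\iota_1,s_2\iota_2)$ commutes with $D$. It is invertible, because
$$f(s_1\iota_1,s_2\iota_2)^2=f(s_1,s_2)^2.\tag{4}$$

**Lemma 3.1.** *If the homology sphere $Y$ is an integral surgery on a link with at most $k$ components, then $B_\tau(C(Y))$ has an $\mathcal O$-linear endomorphism $h$ with $DhD=T^\beta D$.*

*Proof.* We may assume that there are exactly $k$ components. Consider three fillings of $Q^\sharp$:
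$$H=(S^1\times B^3)\,\natural\,(D^2\times T^2),\qquad H_\pm=(D^2\times S^2)\,\natural\,(D^2\times T^2).$$
On $H_-$, twist the bundle additionally along $\{0\}\times S^2$. The flat connection on $H_\pm$ then has holonomy $\pm1$ around the circle in $Q$.

All energies on these fillings lie in $\frac14\mathbb Z$, so only $e=0$ contributes. Only the sign $+$ extends over $D^2\times T^2$. Hence $[H]$ and $[H_\pm]$ lie in the rank two $\mathbb F_2[x,y]$-module spanned by the generators of sign $+$. The reversed fillings $\overline H_\pm$ give linear functionals on this module.

The pairing of $\overline H_\sigma$ with $H_{\sigma'}$ is the invariant of the closed manifold $(S^2\times S^2)\#(S^2\times T^2)$ with the glued bundle. Again only $e=0$ contributes. If $\sigma\ne\sigma'$, there is no flat connection and the invariant is zero. If $\sigma=\sigma'$, there is exactly one. It has no deformations, and its obstruction space is
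$$H^+(S^2\times S^2)\otimes\mathfrak{su}(2)\cong\mathfrak{su}(2),$$
on which $G$ acts by conjugation. This is the sum of the three nontrivial real characters of $G$. In the Kuranishi model, the family count is the count of zeros of a generic section of the associated bundle over $BG$. It is therefore the Euler class
$$w=xy(x+y).$$

So the $2\times2$ matrix with rows $[\overline H_\pm]$, multiplied by the matrix with columns $[H_\pm]$, is $w\cdot\mathrm{Id}$. Since $w\neq0$, their product in the other order is also $w\cdot\mathrm{Id}$. Hence
$$w[H]=f_+[H_+]+f_-[H_-]\qquad\text{for some }f_\pm\in\mathbb F_2[x,y].\tag{5}$$

Let $\gamma_1,\dots,\gamma_k\subset Y$ be the cores of the surgery solid tori. In the interior of $I\times Y^\sharp$, join each $\{1/2\}\times\gamma_i$ by an arc to its own parallel copy of $T^2$. These sets have disjoint neighborhoods diffeomorphic to $H$.

Replace the neighborhoods by copies of $H_\pm$, using the surgery framings. This performs surgery on the loops $\gamma_i$. It turns $I\times Y$ into the trace of the surgery from $Y$ to $S^3$, followed by its reverse. Each of the $2^k$ resulting classes therefore factors through $\widetilde C(S^3)$.

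By (5) and the gluing formula, $w^k\cdot\mathrm{id}$ is an $H^*(G)$-linear combination of these classes. Applying (3) gives
$$w(x\iota_1,y\iota_2)^k=\sum_\sigma i_\sigma p_\sigma+Dh_0+h_0D,$$
where each $p_\sigma$ is a chain map to $B(\widetilde C(S^3))$. That complex has zero differential, so $p_\sigma D=0$. Composing with $D$ on the right gives $Dh_0D=w(x\iota_1,y\iota_2)^kD$. Now pass to the summand of sign $+$, substitute for $x$ and $y$, and use (4). ∎

The next lemma is the reason we can obstruct generation: the bound is independent of the number of factors.

**Lemma 3.2.** *Suppose $2\beta<a$, and let $Y_1,\dots,Y_l$ be as in Lemma 3.1. Modulo $T^{a-2\beta}$, the module $B_\tau(\bigotimes_jC(Y_j))$ has a $\Lambda$-linear endomorphism $h$ with $DhD=T^\beta D$.*

*Proof.* A *bar of length $c$* is a free module on $u,v$ with $Du=T^cv$ and $Dv=0$. Call a differential module *short* if it is a direct sum of bars of length at most $\beta$ and free modules with zero differential. A short module has the required $h$: put $hv=T^{\beta-c}u$ on each bar, and let $h$ vanish on the other basis elements.

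First consider one factor, modulo $T^a$. Smith normal form over $\mathcal O$ gives bases $(u_i)$ and $(v_i)$ with $Du_i=T^{c_i}v_i$. By Lemma 3.1, $T^{\beta+c_i}$ is a multiple of $T^{2c_i}$. So either $c_i\le\beta$ or $c_i\ge a-\beta$. Let $J=\{i:c_i\le\beta\}$.

For $i\in J$, the equation $D^2=0$ gives $Dv_i\equiv0$ modulo $T^{a-\beta}$. Expanding $v_i$ in the basis $(u_j)$, we see that modulo $T^{a-2\beta}$ it lies in the span of the $u_j$ with $j\notin J$. That span consists of cycles. The $v_i$ with $i\in J$ are independent modulo the maximal ideal, so they extend to a basis of it. Thus each factor is short over $\mathcal O$ modulo $T^{a-2\beta}$. Choosing an $\mathbb F_2$-basis of $K$ shows that it is also short over $\Lambda$.

Now work modulo $T^{a-2\beta}$. Suppose that $B_\tau(C)$ is short over $\Lambda$ and $B_\tau(C')$ is short over $\mathcal O$. By (4), letting $s_i$ act as $s_i\iota_i$ defines a second $\mathcal O$-module structure on $B_\tau(C)$, for which $D$ is linear. The identity
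$$s_i(1+\iota_i\otimes\iota_i)=s_i(1+\iota_i)\otimes1+s_i\iota_i\otimes(1+\iota_i)$$
shows that, as differential $\Lambda$-modules,
$$B_\tau(C\otimes C')\cong B_\tau(C)\otimes_{\mathcal O}B_\tau(C'),$$
where the first factor carries the second structure.

The right side is a direct sum of copies of $B_\tau(C)$ and of cones of $T^c:B_\tau(C)\to B_\tau(C)$ with $c\le\beta$. The cone of $T^c$ on a bar of length $c'$ is a sum of two bars of length $\min(c,c')$. So $B_\tau(C\otimes C')$ is short over $\Lambda$, and induction finishes the proof. ∎

Define the *weight* of a monomial $T^ex^iy^jg$ to be $e+(i+j)\tau$.

**Proposition 3.3.** *Let $Y$ be a homology sphere. Let $\beta'>\beta$ and $\nu>0$, with $\nu+3\beta<a$. Suppose the following hold modulo $T^a$ for all sufficiently small perturbations as in §2.2.*

1. *For every generator $g$ of $C(Y)$, the $\theta$-coefficient of $\partial g$ is divisible by $T^{\beta'}$.*
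2. *$B(C(Y))$ contains a boundary $T^\nu X+Z$, where $X$ is a local cycle and all monomials of $Z$ have weight greater than $\nu$.*

*Then $Y$ has infinite order in $\Theta/\Theta_k$.*

*Proof.* Suppose not. The generating set of $\Theta_k$ is closed under orientation reversal. So for some $n\ge1$, the manifold $\#^nY$ is homology cobordant to $\#_jY_j$, with each $Y_j$ as in Lemma 3.1. Put $C=C(Y)^{\otimes n}$ and $C'=\bigotimes_jC(Y_j)$. Lemma 2.1 gives local maps
$$\Phi:B(C)\to B(C'),\qquad\Psi:B(C')\to B(C).$$

The group $G$ fixes $\theta$ and permutes the other generators. So by hypothesis 1, every boundary in $B_\tau(C)$ has $\theta$-coefficient divisible by $T^{\beta'}$.

Taking the cup product with $n-1$ copies of $X$ shows that hypothesis 2 also holds for $B(C)$. After substituting for $x$ and $y$, we get a boundary $T^\nu\zeta\in B_\tau(C)$, where $\zeta$ agrees with a local cycle modulo the maximal ideal of $\mathcal O$. Hence the $\theta$-coefficient of $\Psi\Phi\zeta$ is a unit.

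Apply Lemma 3.2 to the boundary $T^\nu\Phi\zeta$, and then apply $\Psi$. Modulo $T^{a-2\beta}$, we obtain
$$T^{\nu+\beta}\,\Psi\Phi\zeta=T^\nu D(\Psi h\Phi\zeta).$$
The $\theta$-coefficient on the left is a unit times $T^{\nu+\beta}$, which is nonzero. On the right it is divisible by $T^{\nu+\beta'}$. This is a contradiction. ∎

## 4. The small Chern–Simons values

Call $\ell\in\mathbb R$ an *$R$-level* of $Y$ if some $\alpha:\pi_1Y\to SU(2)$ satisfies
$$|\rho(Y,\operatorname{ad}\alpha)|\le R,\qquad \ell\equiv\pm\operatorname{cs}(\alpha)\pmod{\tfrac18\mathbb Z}.$$
Here $\rho$ is the Atiyah–Patodi–Singer invariant and $\operatorname{cs}(\alpha)\in\mathbb R/\mathbb Z$.

Suppose that a generator $g$ of $C(Y)$ is close to $(\alpha,+)$. Then $\delta(g)\equiv\pm8\operatorname{cs}(\alpha)$ modulo $\mathbb Z$. By the index theorem [APS] and the additivity of $\rho$ under connected sum, $\delta(g)=\pm\frac12\rho(Y,\operatorname{ad}\alpha)$ up to a bounded error. The error, including the effect of a small perturbation, is controlled by dimensions of twisted cohomology groups, and hence by the number of generators of $\pi_1Y$. This gives the following principle.

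**(L)** *If $|\ell|\le1$ and $\delta(g)+8\ell$ is an integer of absolute value at most $J$, then $\ell$ is an $R$-level of $Y$. The constant $R$ depends only on $J$ and the number of generators of $\pi_1Y$.*

Fix an algebraically split link with exterior $E$, meridians $\mu_i$ and longitudes $\lambda_i$. Let $Y_m$ be its $-1/m$-surgery, so that $\mu_i=\lambda_i^m$ in $\pi_1Y_m$. This group is a quotient of $\pi_1E$, so the constant in (L) is independent of $m$.

**Lemma 4.1.** *Let $\operatorname{ad}\alpha(\lambda_i)$ have eigenvalues $1,e^{\pm2\pi\sqrt{-1}\,t_i}$, with $t_i\in[0,1)$. Uniformly in $m$ and $\alpha$,*
$$\rho(Y_m,\operatorname{ad}\alpha)=\pm4m\sum_it_i(1-t_i)+O(1).$$

*Proof.* We use the $\rho$-invariant of Kirk and Lesch for manifolds with boundary ([KL1, §8], [KL2, §2]). It depends only on the manifold, the representation and the boundary metric. When a closed manifold is cut along a surface, $\rho$ is additive up to an error bounded by the dimensions of the twisted and untwisted cohomology of that surface. Give each boundary torus the square metric in its coordinates $(\mu,\lambda)$.

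On a fixed manifold with a fixed boundary metric, $\rho$ is bounded on the compact space of unitary representations of a given rank. To see this, represent a convergent sequence of representations by convergent flat connections. Choose a small positive cutoff outside the spectrum of the limiting tangential operator. Impose the boundary conditions defined by the eigenspaces above the cutoff, together with convergent Lagrangians in the span of the small eigenvalues.

These boundary problems converge. Their $\eta$-invariants therefore stay bounded, since $\eta$ is continuous apart from jumps when eigenvalues cross zero [DF, KL1]. Their domains agree, up to bounded codimension, with the domains used to define $\rho$. By eigenvalue interlacing, the two $\eta$-invariants differ by a bounded amount. This proves the claim, so $E$ contributes $O(1)$.

Let $S_n$ be the solid torus with meridian $\mu\lambda^{-n}$. Let $f_t(n)$ be its $\rho$-invariant for the character $\lambda\mapsto e^{2\pi\sqrt{-1}\,t}$, where $0<t<1$. Glue $S_{n_1},S_{n_2},S_{n_3}$ to the product of a pair of pants with a circle, taking $\lambda$ to be the circle factor. The result is the circle bundle over $S^2$ with Euler number $\pm n$, where $n=n_1+n_2+n_3$.

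If $n=0$, its $\rho$-invariant is zero. If $n>0$ and $nt\in\mathbb Z$, the lens space formula [APS] gives $\pm(2nt(1-t)-1)$, with a fixed sign. The middle piece contributes $O(1)$. So $f_t:\mathbb Z\to\mathbb R$ is a quasimorphism with defect bounded independently of $t$, and for rational $t$ its homogenization is $n\mapsto\pm2nt(1-t)$.

A quasimorphism differs from its homogenization by at most its defect. Thus
$$f_t(m)=\pm2mt(1-t)+O(1)$$
uniformly for rational $t$. For $0<t<1$, the solid torus and its boundary are acyclic, so $f_t(m)$ is continuous in $t$. The estimate therefore holds for all $t$. On the $i$th surgery torus, $\operatorname{ad}\alpha$ is the sum of the characters with parameters $0$, $t_i$ and $1-t_i$. Summing the contributions gives the lemma. ∎

Identify $\mathfrak{su}(2)$ with the imaginary quaternions $\mathbb R^3$.

**Lemma 4.2.** *Fix $R$. Along a sequence $m\to\infty$, let $\ell_m>0$ be $R$-levels of $Y_m$, realized by $\alpha_m$, with $\ell_m\to0$. After passing to a subsequence, there are $\xi_i=\xi_{i,m}\in\mathbb R^3$ and constants $c>0$, $p\ge0$ such that*
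$$\alpha_m(\mu_i)=\pm\exp\xi_i,\qquad\alpha_m(\lambda_i)=\pm\exp(\xi_i/m),$$
*and $r=(\sum|\xi_i|^2)^{1/2}$ satisfies*
$$r\sim cm^{-p},\qquad\ell_m\sim\frac{r^2}{4\pi^2(2p+1)m}.\tag{6}$$

*Proof.* By Lemma 4.1, such $\xi_i$ exist with $|\xi_i|\le M$ for a fixed $M$. Let $\mathcal Z$ be the compact semianalytic set of all $(\varepsilon,\alpha,\xi)$ with $\varepsilon\in[0,1]$, $\alpha\in\operatorname{Hom}(\pi_1E,SU(2))$ and $|\xi_i|\le M$ such that
$$\alpha(\mu_i)=\pm\exp\xi_i,\qquad\alpha(\lambda_i)=\pm\exp(\varepsilon\xi_i).$$

We use a variation formula as in Kirk–Klassen [KK]. Let $u,v$ be coordinates dual to $\mu_i,\lambda_i$ on the $i$th boundary torus. There the flat adjoint connection has the form $-\operatorname{ad}\xi_i\,(du+\varepsilon\,dv)$ in a suitable trivialization. After complexifying, this trivialization of an $SU(3)$-bundle extends over $E$. One quarter of the Chern–Simons integral in such a trivialization defines a function
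$$F:\mathcal Z\to\mathbb R/\tfrac14\mathbb Z.$$
Along a path of flat connections $A$, the derivative of the integral is $\pm\frac1{8\pi^2}\int_{\partial E}\operatorname{tr}(A\wedge\dot A)$. Since $\operatorname{tr}(\operatorname{ad}\xi)^2=-8|\xi|^2$, we get
$$dF=\pm\frac{r^2}{4\pi^2}\,d\varepsilon.\tag{7}$$
When $\varepsilon=1/m$, the form $du+\varepsilon\,dv$ extends as a closed form over the surgery torus, and the Chern–Simons integrand vanishes there. Hence $F(1/m,\alpha_m,\xi)\equiv\pm\operatorname{cs}(\alpha_m)$ modulo $\frac14\mathbb Z$.

Take a finite smooth subanalytic cell decomposition of $\mathcal Z$, with $\varepsilon$ as first coordinate [DM]. After passing to a subsequence, our points lie in one cell. This cell submerses onto an interval $(0,\varepsilon_0)$ with connected fibers. By (7), $F$ is constant on the fibers, and then so is $r$.

Thus $r=r(\varepsilon)$ is a bounded subanalytic function. By its Puiseux expansion, either it vanishes near $0$ or $r\sim c\varepsilon^p$ with $c>0$ and $p\ge0$. Also
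$$F=F_0\pm\frac1{4\pi^2}\int_0^\varepsilon r(s)^2\,ds$$
for a constant $F_0$. Since $\ell_m\to0$, we have $F_0\equiv0$ modulo $\frac18\mathbb Z$. So for large $m$,
$$\ell_m=\frac1{4\pi^2}\int_0^{1/m}r(s)^2\,ds.$$
As $\ell_m>0$, the function $r$ does not vanish near $0$, and (6) follows. ∎

From now on put
$$a=\frac1{24(6m-1)},\qquad b=\frac1{16\pi^2m^3}.$$

**Proposition 4.3.** *Fix $N$ and $R$. For all large $m$:*

1. *every $R$-level of $Y_{N,m}$ in $(0,3Nb]$ lies in $[b/2,3b]$;*
2. *every $R$-level of $Y_{1,m}$ in $(0,a]$ lies in $[b/2,3b]$.*

*Proof.* It suffices to show that any sequence $\ell_m$ of such levels has a subsequence along which $\ell_m/b$ tends to $1$, $3/2$ or $2$. Apply Lemma 4.2 and write $\varepsilon=1/m$.

*Part 1.* Since $\ell_m=O(m^{-3})$, equation (6) gives $p\ge1$. Every Wirtinger generator is conjugate to a meridian, so it maps to $\pm(1+O(r))$. Modulo triple commutators, $\lambda_i$ is the product of the commutators $[\mu_j,\mu_l]^{\bar\mu(ijl)}$ over $j<l$ [Mi]. Hence, with one overall sign,
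$$\varepsilon\xi_i=\pm2\sum_{j<l}\bar\mu(ijl)\,\xi_j\times\xi_l+O(r^3).$$
In particular $\varepsilon r=O(r^2)$, so $p=1$. A subsequence of $\pm2\xi/\varepsilon$ converges to a nonzero solution $\eta$ of
$$\eta_i=\sum_{j<l}\bar\mu(ijl)\,\eta_j\times\eta_l.$$
By (6), $\ell_m/b\to|\eta|^2/3$.

Write $u_i,v_j,w_{ij}\in\mathbb R^3$ for the components of $\eta$ belonging to $U_i,V_j,W_{ij}$. The equations are
$$w_{ij}=u_i\times v_j,\qquad u_i=\sum_jv_j\times w_{ij},\qquad v_j=\sum_iw_{ij}\times u_i .$$
Each of $\sum|u_i|^2$, $\sum|v_j|^2$ and $\sum|w_{ij}|^2$ equals $\sum\det(u_i,v_j,w_{ij})$. Call this number $s$, so that $s=|\eta|^2/3>0$.

Let $P=\sum u_iu_i^{\mathsf T}$ and $P'=\sum v_jv_j^{\mathsf T}$. These are symmetric $3\times3$ matrices of trace $s$. Eliminating $w_{ij}$ gives $u_i=(s-P')u_i$ and $v_j=(s-P)v_j$. Therefore
$$P'P=(s-1)P,\qquad PP'=(s-1)P'.$$
If $s\ne1$, transposing the first equation gives $P=P'$. Then $P^2=(s-1)P$, so $s=(s-1)\operatorname{rank}P$. The rank must be $2$ or $3$, giving $s=2$ or $s=3/2$. This proves part 1.

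*Part 2.* It is enough to show that $p=1$, since the preceding argument then applies. From (6) and $\ell_m\le a$ we get $\limsup r\le\pi/6$. So we may assume that $r_i=|\xi_i|<1$ for $i=1,2,3$.

Use the standard presentation of the Borromean rings group. It is generated by three meridians, and each longitude is a commutator of the other two meridians or their inverses. Let $\omega_{ij}$ be the angle between $\xi_i$ and $\xi_j$. For unit quaternions, $|[q,q']-1|=2|\operatorname{Im}q\times\operatorname{Im}q'|$. Thus $|\alpha_m(\lambda_i)-1|\le2\sin^21<2$, so $\alpha_m(\lambda_i)=+\exp(\varepsilon\xi_i)$ for large $m$. It follows that
$$\sin(\varepsilon r_1/2)=\sin r_2\,\sin r_3\,\sin\omega_{23},\tag{8}$$
and cyclically. If one $r_i$ vanished, all would vanish. So they are all positive.

Since $\lambda_1$ is a commutator involving $\mu_2^{\pm1}$, one of the products $\lambda_1\mu_2^{\pm1}$ is conjugate to $\mu_2^{\pm1}$. Comparing real parts gives
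$$|\cos\omega_{12}|=\tan(\varepsilon r_1/2)\cot r_2=O(\varepsilon r_1/r_2).$$
By symmetry it is also $O(\varepsilon r_2/r_1)$, and hence $O(\varepsilon)$. The same holds for the other angles. Now (8) gives $\varepsilon r_1\asymp r_2r_3$, and cyclically. Multiplying two of these relations gives $r_i\asymp\varepsilon$. Thus $p=1$. ∎

## 5. Proof of Theorem B

Let $\Sigma=\Sigma(2,3,6m-1)$, oriented as $-1/m$-surgery on the left-handed trefoil. Equivalently, $\Sigma$ is $(-1,-1,-1/m)$-surgery on the Borromean rings. We use two classical facts of Fintushel–Stern and Furuta ([FS, Fu]; see also [Da, §4]).

- The irreducible flat $SU(2)$-connections on $\Sigma$ are nondegenerate. Their Chern–Simons invariants are odd multiples of $a$ modulo $\mathbb Z$, and in particular are nonzero.
- For some irreducible $\alpha$, there is an odd number of unparametrized index one trajectories of energy $a$ on $\mathbb R\times\Sigma$ from $\alpha$ to the trivial connection.

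The second fact is the count of ends in their proof of linear independence. The Fintushel–Stern invariant $R(2,3,6m-1)$ equals $1$. The moduli space of energy $a$ on the orbifold mapping cylinder is then a 1-manifold with a single reducible endpoint. Its other ends consist of such trajectories glued to flat orbifold connections.

**Lemma 5.1.** *If $2a\le\kappa$, there is $c\in C(\Sigma)$ of degree $1-8a$ with $\partial c\equiv T^a\theta$ modulo $T^{2a}$. Moreover, $\theta$ is a local cycle in $B(C(\Sigma))$ modulo $T^a$.*

*Proof.* All energies in $C(\Sigma)$ are multiples of $a$, and nonconstant trajectories leaving $\theta$ have positive energy. This gives the second claim.

For the first claim we use the holonomy construction from the connected sum theorem ([Do, §7.4], [Sc]). Consider the 1-handle cobordism from $\Sigma\sqcup T^3$ to $\Sigma^\sharp$, with incoming limits $\alpha$ and $\theta$. Parallel transport along a line joining the two incoming ends defines a map from each moduli space to $SO(3)$. Cut down by a generic value of this map. Let $c$ count the resulting points in the three-dimensional moduli spaces with $e=0$ and outgoing limit of sign $+$.

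Now cut down the four-dimensional moduli spaces with $e<2a$ and outgoing limit $g$ of sign $+$, and count their ends. If $e=0$, breaking occurs only at the outgoing end. So the $T^0$ term of $\partial c$ vanishes.

If $e=a$, the Chern–Simons values force $g=\theta$. Breaking at the outgoing end uses all the energy, and contributes the coefficient of $T^a\theta$ in $\partial c$. The only other breaking is at $\Sigma$. It consists of a trajectory of energy $a$ from $\alpha$ to the trivial connection, followed by the unique, regular flat connection on the cobordism with these limits. The gluing parameter is $SO(3)$, and the holonomy map has degree one on it. So there is an odd number of these ends.

Thus $\partial c\equiv T^a\theta$ modulo $T^{2a}$. Replace $c$ by its component of degree $1-8a$. ∎

Fix $N>24k$, and set
$$\tau=\frac{4b}N,\qquad\nu=3Nb,\qquad\beta=3k\tau=\frac{12kb}N<\beta'=\frac b2 .$$
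Choose $R$ as in (L) for $J=N^2$, valid for all $Y_{N,m}$ and $Y_{1,m}$. Take $m$ so large that Proposition 4.3 holds, $2a\le\kappa$, and $\nu+3\beta'<a$. This choice depends only on $N$, and not on any perturbation. We verify the two hypotheses of Proposition 3.3 for $Y_{N,m}$.

**Hypothesis 1.** If $T^e\theta$ occurs in $\partial g$, then $e>0$ and $\delta(g)+8e=1$. By (L), $e$ is an $R$-level. Proposition 4.3(1) gives $e\ge b/2=\beta'$.

**Hypothesis 2.** A $-1/m$-surgery is the same as $-1$-surgery on $m$ parallel, Seifert-framed copies of the curve. Since our links are algebraically split, this gives negative definite 2-handle cobordisms
$$\Sigma\longrightarrow Y_{1,m},\qquad \#^NY_{1,m}\longrightarrow Y_{N,m}.$$
Lemma 2.1(2) applies to both.

Let $\Phi$ be the local map of the first cobordism, and let $\phi$ be its reduction modulo $(x,y)$. With $c$ from Lemma 5.1, every monomial $T^eg$ of $\phi(c)$ satisfies
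$$\delta(g)+8(a-e)=1.$$
So $a-e$ is an $R$-level of $Y_{1,m}$, and Proposition 4.3(2) gives $a-e\le3b$. We may therefore write $\phi(c)=T^{a-3b}c'$ with $c'$ homogeneous. Then
$$\partial c'\equiv T^{3b}\phi(\theta)\pmod{T^a}.$$

From now on work modulo $T^a$. The cycle $X_1=\Phi(\theta)$ is local, and
$$Dc'=T^{3b}X_1+Z_1,\qquad Z_1\in(x,y)\,B(C(Y_{1,m})).$$
Thus $T^{3b}X_1$ and $Z_1$ are homologous cycles. So are their $N$th cup powers. Send these to $B(C(Y_{N,m}))$ using Lemma 2.1(3) and the second cobordism. We obtain a boundary
$$T^\nu X+Z,$$
where $X$ is a local cycle and $Z\in(x,y)^NB(C(Y_{N,m}))$ is homogeneous of degree $-8\nu$.

Let $T^ex^iy^jg$ be a monomial of $Z$, and put $q=i+j\ge N$. If $q>N^2$, its weight is at least $q\tau>4Nb>\nu$.

If $q\le N^2$, homogeneity gives
$$\delta(g)+8(\nu-e)=q.$$
So $\nu-e$ is an $R$-level of $Y_{N,m}$, and it is at most $3Nb$. By Proposition 4.3(1), it is at most $3b$. The weight therefore satisfies
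$$e+q\tau\ge(\nu-3b)+4b>\nu .$$

Both hypotheses of Proposition 3.3 hold, so $Y_{N,m}$ has infinite order in $\Theta/\Theta_k$. This proves Theorem B, and with it Theorem A. ∎
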